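\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,stmaryrd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corA}{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Br}{\mathcal{B}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\pt}[1]{\llbracket #1\rrbracket}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}

\begin{document}
\setlength\parskip{5pt}

\title[Asymptotics at branch point singularities]{Asymptotics at branch point
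singularities:\\ a short proof for Dirichlet energy minimizing multi-valued
functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Almgren, a Dirichlet energy minimizing multi-valued function of
$n$ variables is regular outside a set of dimension at most $n-2$. Krummel and
Wickramasekera proved that at $\Ha^{n-2}$-a.e.\ branch point such a function,
once harmonic averages are removed, converges at a power rate to unique
cylindrical tangent functions. We give a short proof of their theorem that
involves no linearization about a tangent function. It rests on one inequality,
valid for every minimizer, which bounds the Weiss energy by the squared $L^2$
norms of the homogeneity defect and of the derivatives along any $(n-2)$-plane.
The proof shows in addition that the exceptional set has dimension at most
$n-3$. It also recovers the rectifiability and the locally finite decomposition
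of the branch set.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^n$ be open, $n\ge2$, and let $u:\Omega\to\A_q(\R^m)$ be a
locally Dirichlet energy minimizing $q$-valued function, or briefly a
\emph{minimizer}. This article concerns the leading term of $u$ at a typical
point of its branch set $\Br_u$, the set of points near which $u$ cannot be
written as a superposition of $q$ single-valued harmonic functions. We write
$\Sigma_u\supset\Br_u$ for the singular set, and $\Sigma_{u,q}$, $\Br_{u,q}$ for
the parts of these two sets on which all $q$ values of $u$ coincide. The average
of the values of $u$ is a harmonic function $u_a$. Section~\ref{sec:prelim}
contains the precise definitions.

\subsection{The work of Almgren and of Krummel and Wickramasekera}
Almgren \cite{Alm} proved that minimizers are H\"older continuous and that
$\dim_{\Ha}\Sigma_u\le n-2$. His frequency function produces non-zero
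homogeneous tangent functions at the points of $\Sigma_{u,q}$, but only along
subsequences of scales. For $n=2$, uniqueness of the tangent function, with a
rate, is proved by De~Lellis and Spadaro in \cite{DS}.

In all dimensions, uniqueness with a rate at $\Ha^{n-2}$-a.e.\ point is due to
Krummel and Wickramasekera, in \cite{KW13} for $q=2$ and in \cite{KW} for general
$q$. Their proof follows the blow-up method of Simon \cite{Sim93}, and treats
higher multiplicity with techniques from \cite{Wic}. The minimizer is written as
a multi-valued graph over a cylindrical function, the excess is shown not to
concentrate at the axis, and the homogeneous solutions of the resulting limit
problem are classified. Their recent work on area minimizing currents
\cite{KW3,KW4} follows the same scheme. We know of no other proof for general
$n$ and $q$.

\subsection{The present work}
We prove the main theorem of \cite{KW} without any of these three steps, and with
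a smaller exceptional set. Throughout, a set of dimension at most $n-3$ is
understood to be empty if $n=2$. For coprime $k,q_0$, the symbol
$\re(c\,z^{k/q_0})$ stands for the $q_0$-valued function
$\sum_{w^{q_0}=z}\pt{\re(c\,w^k)}$.

\begin{thmA}
Let $q\ge2$ and let $u:\Omega\to\A_q(\R^m)$ be a minimizer. The following holds
for every $Z\in\Sigma_{u,q}$ outside a set of Hausdorff dimension at most $n-3$,
and so in particular for $\Ha^{n-2}$-a.e.\ $Z\in\Br_{u,q}$. There are a rotation
$Q_Z$ of $\R^n$ and a non-zero average-free minimizer
\begin{equation}\label{eq:form}
\varphi^{(Z)}(X)=\sum_{j=1}^q\pt{\varphi^{(Z)}_j(X)}
=(q-p_Zq_Z)\pt{0}+\sum_{l=1}^{p_Z}\re\big(c^{(Z)}_l(x_1+ix_2)^{k_Z/q_Z}\big),
\end{equation}
where $k_Z,q_Z$ are coprime positive integers, $1\le p_Z\le q/q_Z$ and
$c^{(Z)}_l\in\mathbb C^m\setminus\{0\}$, and there are numbers
$\rho_Z,\mu_Z,C_Z>0$, such that on $B_{\rho_Z}$
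\[
u(Z+X)=\sum_{j=1}^q\pt{u_a(Z+X)+\varphi^{(Z)}_j(Q_ZX)+\epsilon^{(Z)}_j(X)},
\qquad \sum_{j=1}^q\epsilon^{(Z)}_j=0,
\]
with
\[
\sigma^{-n}\int_{B_\sigma}\sum_{j=1}^q|\epsilon^{(Z)}_j|^2
\le C_Z\,\sigma^{2k_Z/q_Z+2\mu_Z}\qquad\text{for }0<\sigma<\rho_Z .
\]
The function $\varphi^{(Z)}\circ Q_Z$ is unique. For $\Ha^{n-2}$-a.e.\ $Z$ the
exponent $\mu_Z$ can be taken to depend only on $n,m,q$ and $k_Z/q_Z$. If $n=2$,
then $\Sigma_{u,q}$ is discrete and $Q_Z$ can be taken to be the identity.
\end{thmA}

\begin{corA}
Near each $Z\in\Br_u$ outside a set of Hausdorff dimension at most $n-3$, the
minimizer $u$ is a superposition of finitely many minimizers. Each of these is
either a single-valued harmonic function or has at $Z$ an expansion as in
Theorem~A, and at least one is of the second kind.
\end{corA}

The same estimates give the structure theorem of \cite{KW}.

\begin{thmB}
Let $u:\Omega\to\A_q(\R^m)$ be a minimizer, and let $S_k$ be the set of points of
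$\Br_u$ at which $u$ has exactly $k$ distinct values.
\begin{itemize}
\item[(i)] $\Br_u=S_1\cup\dots\cup S_{q-1}$, and each $\bigcup_{l<k}S_l$ is
closed in $\Omega$.
\item[(ii)] If $B\subset\Omega\setminus\bigcup_{l<k}S_l$ is a closed ball, then
$S_k\cap B$ is a finite disjoint union of locally compact, countably
$(n-2)$-rectifiable sets, each having finite $\Ha^{n-2}$ measure near each of its
points. In particular $\Br_u$ is countably $(n-2)$-rectifiable.
\item[(iii)] If an open ball $B\subset\Omega$ meets $\Br_u$, then
$\Ha^{n-2}(\Br_u\cap B)>0$.
\end{itemize}
\end{thmB}

Part (iii) is worded with closed balls in \cite{KW}. For $n\ge3$ the ball has to
be open, since a closed ball can touch the axis of a branched cylindrical
minimizer in a single point. Theorem~C of \cite{KW} is a separate result for
$q=2$, quoted there from \cite{KW13}, and is not considered here.

Apart from textbook analysis, the proof of Theorem~A uses only the four basic
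results of Almgren listed in Section~\ref{sec:almgren}. No result of \cite{KW}
and no rectifiability theorem is assumed.

\subsection{Other related work and the sources of the method}
The new ingredients are the inequality of Theorem~\ref{thm:key}, the estimate on
tori behind it (Lemma~\ref{lem:torus}), and its use at several points at once in
Lemma~\ref{lem:slow}. The other ideas have the following origins.

The vector field used in Section~\ref{sec:II}, and the decomposition of a ball
into tori, come from \cite{Sim93} by way of \cite[Theorem~7.2]{KW}. There they
serve to bound the homogeneity defect by the distance to a nearby cylindrical
function. The passage from a decay lemma to Theorem~B also follows
\cite{Sim93,KW}. Closest in spirit to Theorem~\ref{thm:key} is Simon's work on
harmonic maps \cite{Sim95}, where an energy excess is controlled through a
\L ojasiewicz inequality on cross-sections. Induction on $q$ by removing the
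average and separating sheets goes back to Almgren.

Subtracting the homogeneity defects at two points to obtain a directional
derivative is a standard device. It is central to the work of De~Lellis,
Marchese, Spadaro and Valtorta \cite{DMSV}, who prove rectifiability together
with a Minkowski content bound for $\Sigma_{u,q}$. That bound is stronger than
Theorem~B(ii) for $k=1$, but their result does not include an expansion.

Franceschini and Serra \cite{FS}, building on \cite{FRS}, obtained an expansion
outside an $(n-3)$-dimensional set for the thin obstacle problem. From them we
take the observation that improvement at a positive proportion of scales is
enough, and that this fails only on a set of dimension $n-3$. The count in
Lemma~\ref{lem:cover} is that of Cheeger and Naber \cite{CN}. Also for the thin
obstacle problem, Colombo, Spolaor and Velichkov \cite{CSV} deduced a.e.\
uniqueness of blow-ups from rectifiability. Finally, the quantities of
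Section~\ref{sec:mono} are weighted forms of Almgren's frequency and of the
energy of Weiss \cite{Wei}; for such weights see \cite{Kuk,DMSV}.

\section{An outline of the proof and a guide to the sections}

Fix a degree $\alpha>0$. The function $h_Z=(X-Z)\cdot Du-\alpha u$ measures the
failure of $u$ to be homogeneous of degree $\alpha$ about $Z$. The Weiss energy
$W(Z,\rho)$ is a scaled integral of $u\cdot h_Z$ over $B_\rho(Z)$, and
$\rho\,\partial_\rho W$ is twice the scaled integral of $|h_Z|^2$. Power decay of
$W(Z,\cdot)$ gives the expansion at $Z$. The difficulty is that $W$ is linear in
$h_Z$, whereas its derivative is quadratic.

\noindent{\bf Step 1} (Section~\ref{sec:I}). Write $X=(re^{i\theta},y)$. On a
solid torus around the axis $\{r=0\}$ we bound
$\int(|D_\theta u|^2-\alpha^2|u|^2)$ by
$\int(|rD_ru-\alpha u|^2+r^2|D_yu|^2)$. For $q=1$ this comes from the gap between
$\alpha$ and the next Fourier frequency. For $q\ge2$ we remove the average. If
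the second integral is then small compared with $\int|u|^2$, the function
separates, on a finite cover of the torus, into minimizers with fewer values.
Both integrals are additive under these operations, so induction applies.

\noindent{\bf Step 2} (Section~\ref{sec:II}). One domain variation shows that
$2\alpha W$ equals $\int(|D_\theta u|^2-\alpha^2|u|^2)$ up to terms quadratic in
$h_Z$ and $D_yu$. Summing Step~1 over tori gives $W\le C\int(|h_Z|^2+|D_yu|^2)$.
No reference function appears in this inequality, so the separations made on
different tori need not be compatible. This is why branch points of lower
multiplicity cause no trouble.

\noindent{\bf Step 3} (Section~\ref{sec:decay}). Given $n-1$ points in general
position, the derivatives along the plane through them are combinations of the
defects $h_Z$ at those points. By Step~2, $W$ must drop by a fixed factor at one
of them. So at each scale the points where $W$ does not drop lie near an
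$(n-3)$-plane. Counting cubes shows that, outside a small set, $W$ drops at a
fixed proportion of the scales.

Sections~\ref{sec:prelim} and~\ref{sec:mono} contain standard material. The main
estimates are stated in Section~\ref{sec:statements}, and Theorems~A and~B are
deduced in Section~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Multi-valued functions}
We write $B_\rho(Z)$ for open balls in $\R^n$, and $B_\rho=B_\rho(0)$. The space
$\A_q(\R^m)$ consists of the sums $a=\sum_{j=1}^q\pt{a_j}$ of $q$ Dirac masses in
$\R^m$. Its metric is given by
$\G(a,b)^2=\min_\pi\sum_j|a_j-b_{\pi(j)}|^2$, the minimum being over
permutations, and $|a|=\G(a,q\pt0)$. Sums of multi-valued functions are
superpositions, that is, sums of measures. Real scaling factors act on the
values. For $u=\sum_j\pt{u_j}$ we put $u_a=q^{-1}\sum_ju_j$ and
$u_f=\sum_j\pt{u_j-u_a}$, and we call $u$ \emph{average-free} if $u_a=0$. A
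\emph{zero} of $u$ is a point where $u=q\pt0$.

For the Sobolev space $W^{1,2}$ of $q$-valued functions see \cite{DS}. If
$u\in W^{1,2}$ and $b\in\A_q(\R^m)$, then $\G(u,b)\in W^{1,2}_{\rm loc}$ and
$|D_e\G(u,b)|\le|D_eu|$ a.e., for every direction $e$. Linear expressions in $u$
and $Du$ are formed value by value, and their inner products are summed over the
values. For example, $u\cdot D_eu=\sum_ju_j\cdot D_eu_j$.

\subsection{Energy minimizing functions}\label{sec:almgren}
A \emph{minimizer} on $\Omega$ is a function
$u\in W^{1,2}_{\rm loc}(\Omega;\A_q(\R^m))$ which, on every ball
$B\subset\subset\Omega$, minimizes $\int_B|Du|^2$ for its boundary values. A
point is \emph{regular} if near it $u=\sum_j\pt{u_j}$ with harmonic $u_j$, any
two of which are either identical or nowhere equal. The remaining points form the
relatively closed set $\Sigma_u$. We use the following results of Almgren
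\cite[Chapter~2]{Alm}; the numbers in brackets refer to \cite{DS}.

\begin{itemize}
\item[(A1)] [Proposition 3.1] For Lipschitz $\zeta:\Omega\to\R$ and
$\xi:\Omega\to\R^n$ with compact support,
\begin{gather}
\int\zeta|Du|^2=-\int\sum_jD_j\zeta\;u\cdot D_ju,\label{eq:outer}\\
\int\Big(|Du|^2\Div\xi-2\sum_{j,l}D_j\xi^l\,D_ju\cdot D_lu\Big)=0.
\label{eq:inner}
\end{gather}
The first identity gives the Caccioppoli inequality
$\int\zeta^2|Du|^2\le4\int|D\zeta|^2|u|^2$.
\item[(A2)] [Theorems 0.9 and 3.9, Proposition 3.20] Minimizers are locally
H\"older continuous. A sequence of minimizers bounded in $L^2_{\rm loc}(\Omega)$
has a subsequence $u_\nu$ converging locally uniformly to a minimizer $u$, and
$\int\zeta|Du_\nu|^2\to\int\zeta|Du|^2$ for all $\zeta\in C_c(\Omega)$.
\item[(A3)] [Lemma 3.23] If $u$ is a minimizer, then $u_a$ is harmonic and $u_f$
is a minimizer.
\item[(A4)] [Theorem 0.11] $\dim_{\Ha}\Sigma_u\le n-2$.
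\end{itemize}

If a minimizer is a superposition of continuous functions with pairwise disjoint
graphs, then each summand is a minimizer. Indeed, each summand is locally a
Lipschitz function of $u$, so lies in $W^{1,2}_{\rm loc}$, and a competitor for
one summand gives a competitor for $u$.

\section{Monotonicity formulae and their first consequences}\label{sec:mono}

Let $u$ be a minimizer on $\Omega$ and let $\alpha>0$. For
$B_\rho(Z)\subset\subset\Omega$ put
\[
u_{Z,\rho}(X)=\rho^{-\alpha}u(Z+\rho X),\qquad h_Z=(X-Z)\cdot Du-\alpha u,
\]
and
\begin{gather*}
H(Z,\rho)=\rho^{-n-2\alpha}\int_{B_\rho(Z)}|u|^2,\qquad
W(Z,\rho)=\rho^{-n-2\alpha}\int_{B_\rho(Z)}u\cdot h_Z,\\
P(Z,\rho)=\rho^{-n-2\alpha}\int_{B_\rho(Z)}|h_Z|^2 .
\end{gather*}
A subscript indicates the function when necessary.

\begin{lemma}\label{lem:mono}
We have $\rho\,\partial_\rho H=2W$ and $\rho\,\partial_\rho W=2P$. For
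$\sigma<\rho$,
\begin{equation}\label{eq:length}
\int_{B_1}\G(u_{Z,\rho},u_{Z,\sigma})^2
\le\tfrac12\log(\rho/\sigma)\,\big(W(Z,\rho)-W(Z,\sigma)\big).
\end{equation}
\end{lemma}

\begin{proof}
Take $Z=0$ and omit it from the notation. For a.e.\ $X\in B_1$ the curve
$\rho\mapsto u_{0,\rho}(X)$ is locally absolutely continuous, with
$\rho\,\partial_\rho u_{0,\rho}(X)=\rho^{-\alpha}h(\rho X)$. Since
$H(\rho)=\int_{B_1}|u_{0,\rho}|^2$, this gives $\rho H'=2W$.

By \eqref{eq:outer} with $\zeta=\frac12(\rho^2-|X|^2)^+$,
\begin{equation}\label{eq:I}
I(\rho):=\tfrac12\rho^{-n-2\alpha}\int_{B_\rho}(\rho^2-|X|^2)|Du|^2
=\rho^{-n-2\alpha}\int_{B_\rho}u\cdot(X\cdot Du)=W+\alpha H .
\end{equation}
By scaling it suffices to compute $W'$ at $\rho=1$. The choice
$\xi=\frac12(1-|X|^2)^+X$ in \eqref{eq:inner} gives
$\int_{B_1}|Du|^2=nI(1)+2\int_{B_1}|X\cdot Du|^2$. Hence
\[
I'(1)=\int_{B_1}|Du|^2-(n+2\alpha)I(1)=2\int_{B_1}(X\cdot Du)\cdot h .
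\]
Subtracting $\alpha H'(1)=2\alpha\int_{B_1}u\cdot h$ we get $W'(1)=2P(1)$.

By Minkowski's inequality the left side of \eqref{eq:length} is at most
$(\int_\sigma^\rho P(t)^{1/2}\,dt/t)^2$. The Cauchy--Schwarz inequality now gives
\eqref{eq:length}.
\end{proof}

Suppose that $\Omega$ is connected and $u$ is non-zero, meaning not identically
$q\pt0$. The \emph{frequency function} $N_u(Z,\rho)=\alpha+W/H$ does not depend
on $\alpha$, by \eqref{eq:I}. Where $H>0$ we have
\begin{equation}\label{eq:logH}
\rho\,\partial_\rho N_u=2(PH-W^2)/H^2\ge0,\qquad
\rho\,\partial_\rho\log H=2(N_u-\alpha).
\end{equation}
Integration shows that if $H(Z,\cdot)$ is positive at one radius, it is positive
at all smaller radii. By connectedness $u$ vanishes on no ball, so $N_u$ is
always defined. The \emph{frequency}
$\N_u(Z)=\lim_{\rho\downarrow0}N_u(Z,\rho)$ is, by \eqref{eq:logH}, the order of
vanishing of $u$ at $Z$ in the $L^2$ sense. Thus it agrees with Almgren's
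frequency, and by H\"older continuity it is positive exactly at the zeros of $u$.
If $\N_u(Z)\ge\alpha$, then $W(Z,\cdot)\ge0$.

If minimizers $u_\nu$ converge locally uniformly to a non-zero $u$ and
$Z_\nu\to Z\in\Omega$, then $H$, $W$ and $N$ at $(Z_\nu,\rho)$ converge to their
values for $u$ at $(Z,\rho)$, by (A2) and \eqref{eq:I}. Monotonicity then gives
\begin{equation}\label{eq:usc}
\N_u(Z)\ge\limsup_{\nu\to\infty}\N_{u_\nu}(Z_\nu).
\end{equation}
In particular $\N_u$ is upper semicontinuous, hence bounded on compact sets.

If $u$ is also average-free, it would vanish identically near a regular zero.
So in this case $\Sigma_{u,q}$ is exactly the set of zeros of $u$.

\begin{lemma}\label{lem:tangent}
Let $\alpha>0$ and $R_\nu\to\infty$. Let $u_\nu$ be average-free minimizers on
$B_{2R_\nu}$ with $\|u_\nu\|_{L^2(B_1)}=1$, $\N_{u_\nu}(0)\ge\alpha$ and
$N_{u_\nu}(0,R_\nu)\to\alpha$. Then a subsequence converges locally uniformly on
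$\R^n$ to a non-zero average-free minimizer $\varphi$, homogeneous of degree
$\alpha$. The set $S(\varphi)=\{\N_\varphi\ge\alpha\}$ is a linear subspace of
dimension at most $n-2$, and $\varphi$ is invariant under translation along it.
\end{lemma}

\begin{proof}
By \eqref{eq:logH} the sequence is bounded in $L^2_{\rm loc}(\R^n)$, so (A2)
provides a limit $\varphi$ with $\|\varphi\|_{L^2(B_1)}=1$ and
$N_\varphi(0,\cdot)\equiv\alpha$. Thus $W_\varphi(0,\cdot)\equiv0$, and $\varphi$
is homogeneous by \eqref{eq:length}.

Let $Y\in S(\varphi)$. Since $N_\varphi(Y,\rho)=N_\varphi(Y/\rho,1)\to\alpha$ as
$\rho\to\infty$, monotonicity gives $W_\varphi(Y,\cdot)\equiv0$, and so $h_Y=0$.
Hence $Y\cdot D\varphi=h_0-h_Y=0$. Conversely, if $Y\cdot D\varphi=0$, then
$\varphi$ is invariant along $Y$ and $\N_\varphi(Y)=\alpha$. So $S(\varphi)$ is a
subspace. It lies in $\Sigma_\varphi$, and (A4) bounds its dimension.
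\end{proof}

Let $u$ be non-zero and average-free, $Z\in\Sigma_{u,q}$ and $\alpha=\N_u(Z)$.
The lemma applies to $u_{Z,\rho_\nu}/\|u_{Z,\rho_\nu}\|_{L^2(B_1)}$ for any
$\rho_\nu\downarrow0$, with $R_\nu=\rho_\nu^{-1/2}$. The limits $\varphi$ are the
\emph{tangent functions} of $u$ at $Z$. We call $\varphi$ \emph{cylindrical} if
$\dim S(\varphi)=n-2$.

\section{Statements of the main results}\label{sec:statements}

For a subspace $L\subset\R^n$ we write $|D_Lu|^2=\sum_j|D_{e_j}u|^2$, where
$(e_j)$ is an orthonormal basis of $L$. The following inequality carries no
smallness hypothesis and no hypothesis on the frequency.

\begin{theorem}\label{thm:key}
Let $\alpha>0$, let $u$ be a minimizer on $B_{2\rho}(Z)$, and let $L$ be any
$(n-2)$-dimensional subspace of $\R^n$. Then
\[
W(Z,\rho)\le C\rho^{-n-2\alpha}\int_{B_{2\rho}(Z)}
\big(|h_Z|^2+\rho^2|D_Lu|^2\big),\qquad C=C(n,m,q,\alpha).
\]
\end{theorem}

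It is proved in Sections~\ref{sec:I} and~\ref{sec:II}. In Section~\ref{sec:decay}
we deduce from it the following decay lemma.

\begin{lemma}\label{lem:main}
Let $\alpha>0$, $d\in(n-3,n-2]$ and $\tau\in(0,1)$. There are
$\mu=\mu(n,m,q,\alpha,d)\in(0,1)$ and $C=C(n,m,q,\alpha,d,\tau)$ such that, for
every non-zero minimizer $u$ on $B_3$, we can write
$B_1\cap\{\N_u\ge\alpha\}=G\cup T$ where:
\begin{itemize}
\item[(i)] $T$ is empty if $n=2$, and otherwise is covered by countably many sets
$F_j$ with $\sum_j(\diam F_j)^d\le\tau$;
\item[(ii)] for each $Z\in G$ there is a minimizer $\psi^{(Z)}$ on $\R^n$,
homogeneous of degree $\alpha$ and possibly zero, such that
\begin{equation}\label{eq:decay}
\int_{B_1}\G(u_{Z,\rho},\psi^{(Z)})^2\le C\rho^{2\mu}\,W(Z,1)
\qquad\text{for }0<\rho\le1 .
\end{equation}
\end{itemize}
\end{lemma}

Theorems~A and~B will follow from the next result, which contains
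\cite[Theorem~5.7]{KW}. Let $\Lambda$ be the set of fractions $k/l$ with integers
$k\ge1$ and $1\le l\le q$. Every bounded subset of $\Lambda$ is finite.

\begin{theorem}\label{thm:main}
Let $u$ be a non-zero average-free minimizer on a connected open set $\Omega$.
\begin{itemize}
\item[(a)] The points of $\Sigma_{u,q}$ with no cylindrical tangent function form
a set of dimension at most $n-3$. At the other points of $\Sigma_{u,q}$ the
frequency belongs to $\Lambda$, and so takes finitely many values on each compact
subset of $\Omega$. If $n=2$, then $\Sigma_{u,q}$ is discrete.
\item[(b)] For each $Z\in\Sigma_{u,q}$ outside a set of dimension at most $n-3$
there is a unique non-zero, average-free, cylindrical minimizer $\psi^{(Z)}$,
homogeneous of degree $\alpha=\N_u(Z)$, such that for some $\mu_Z,C_Z>0$ and all
small $\rho$
\begin{equation}\label{eq:expansion}
\rho^{-n}\int_{B_\rho}\G\big(u(Z+X),\psi^{(Z)}(X)\big)^2\,dX
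\le C_Z\,\rho^{2\alpha+2\mu_Z}.
\end{equation}
For $\Ha^{n-2}$-a.e.\ $Z$ one can take $\mu_Z=\mu(n,m,q,\alpha,n-2)$.
\item[(c)] For each $\alpha>0$ there is an open set
$V_\alpha\supset\{\N_u=\alpha\}$ such that $V_\alpha\cap\{\N_u\ge\alpha\}$ is
countably $(n-2)$-rectifiable and has locally finite $\Ha^{n-2}$ measure in
$V_\alpha$.
\end{itemize}
\end{theorem}

\section{A priori estimates: Part I}\label{sec:I}

Fix $\alpha>0$ and write $X=(x,y)=(re^{i\theta},y)\in\R^2\times\R^{n-2}$. For
$0<t<1$ let
\[
U_t=\{(r,y)\in\R^{n-1}:(r-1)^2+|y|^2<t^2\}.
\]
The induction on $q$ requires us to work on finite covers of the solid torus
$\{X:(r,y)\in U_t\}$.

\begin{definition}
For an integer $k\ge1$, let $\T(q,k,t)$ be the class of continuous functions
$u:U_t\times\R\to\A_q(\R^m)$ of $(r,y,\theta)$ which are $2\pi k$-periodic in
$\theta$ and have the following property. For every ball $B$ in the solid torus
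and every continuous choice of $\theta$ on $B$, the resulting function of
$X\in B$ is a minimizer.
\end{definition}

The results of Section~\ref{sec:almgren} apply to this class ball by ball. We
first describe its elements of the form $r^\alpha\gamma(\theta)$.

\begin{lemma}\label{lem:cyl}
If $\varphi\in\T(q,k,t)$ and $r^{-\alpha}\varphi$ depends only on $\theta$, then
\[
\varphi=\sum_{j=1}^Jq_j\pt{r^\alpha\gamma_j(\theta)},\qquad
\gamma_j(\theta)=\re(c_je^{i\alpha\theta}),
\]
with multiplicities $q_j\ge1$ and $c_j\in\mathbb C^m$, where
$\gamma_1(\theta),\dots,\gamma_J(\theta)$ are distinct for every $\theta$.
Multiplication by $e^{2\pi ik\alpha}$ permutes the $c_j$ and preserves their
multiplicities. If $\varphi$ is non-zero and average-free, then $J\ge2$.
\end{lemma}

\begin{proof}
Regularity is preserved by dilations and by translations in $y$. So if $\varphi$
were singular at one point of $U_t\times\{\theta\}$, it would be singular on the
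whole of this $(n-1)$-dimensional set, contrary to (A4). Thus $\varphi$ is
regular everywhere.

The graph of $\gamma=r^{-\alpha}\varphi$ is therefore a finite covering of $\R$
with locally constant multiplicity. Hence it is a disjoint union of graphs of
functions $\gamma_j:\R\to\R^m$. Each $r^\alpha\gamma_j(\theta)$ is harmonic,
which means that $\gamma_j''+\alpha^2\gamma_j=0$. The shift
$\theta\mapsto\theta+2\pi k$ preserves $\gamma$ and so permutes the $\gamma_j$.
Finally, an average-free function with $J=1$ is zero.
\end{proof}

\begin{corollary}\label{cor:cyl}
After a rotation of $\R^n$, which is not needed if $n=2$, a cylindrical tangent
function has the form \eqref{eq:form}. Its degree belongs to $\Lambda$, and it
has no zeros outside $S(\varphi)$.
\end{corollary}

\begin{proof}
Rotate $S(\varphi)$ to $\{x=0\}$ and apply Lemma~\ref{lem:cyl} with $k=1$. Some
$c_j$ is non-zero, so $e^{2\pi i\alpha}$ is a root of unity of some order
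$q_0\le q$, and $q_0$ is the denominator of $\alpha$ in lowest terms. The orbit
of each non-zero $c_j$ has $q_0$ elements and contributes $q_j$ copies of
$\re(c_j(x_1+ix_2)^\alpha)$. The last assertion holds because $J\ge2$.
\end{proof}

Let $\av{f}$ denote the mean of a periodic function of $\theta$; it does not
depend on the period used. For $u\in\T(q,k,t)$ define functions of $(r,y)$ by
\[
a[u]=\av{|D_\theta u|^2-\alpha^2|u|^2},\qquad
e[u]=\av{|rD_ru-\alpha u|^2+r^2|D_yu|^2}.
\]
Both are sums, over the values of $u$, of a quadratic form in the value and its
derivative. They are therefore additive under superposition, and
\begin{equation}\label{eq:additive}
a[u]=q\,a[u_a]+a[u_f],\qquad e[u]=q\,e[u_a]+e[u_f].
\end{equation}
Integrals over subsets of $\R^{n-1}$ are taken with respect to $dr\,dy$.

\begin{lemma}\label{lem:torus}
For all $q,k\ge1$ and $0<s<t<1$ there is $C=C(n,m,q,\alpha,k,s,t)$ such that
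\begin{equation}\label{eq:torus}
\int_{U_s}a[u]^+\le C\int_{U_t}e[u]\qquad\text{for all }u\in\T(q,k,t).
\end{equation}
\end{lemma}

\begin{proof}
We argue by induction on $q$, for all $k,s,t$ simultaneously.

\emph{The case $q=1$.} Here $u$ is smooth and
$(rD_r)^2u+D_\theta^2u+r^2\Delta_yu=0$. Let $v$ be obtained from $u$ by deleting
the finitely many Fourier modes $e^{ij\theta/k}$ with $|j|/k\le\alpha$. Then $v$
solves the same equation. If $\lambda$ is the least multiple of $1/k$ greater
than $\alpha$, Parseval's identity gives
\begin{equation}\label{eq:gap}
a[u]^+\le a[v],\qquad e[v]\le e[u],\qquad
(\lambda^2-\alpha^2)\av{|v|^2}\le a[v].
\end{equation}
In terms of $g=rD_rv-\alpha v$ the equation reads
\[
-D_\theta^2v-\alpha^2v=rD_rg+\alpha g+r^2\Delta_yv .
\]
Choose $\chi\in C_c^\infty(U_t)$ with $\chi=1$ on $U_s$. Take the inner product
with $\chi^2v/r$, average in $\theta$, and integrate by parts. This gives
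\[
\int_{U_t}\frac{\chi^2}{r}\big(a[v]+e[v]\big)
=-2\int_{U_t}\chi\av{v\cdot\big(g\,D_r\chi+r\,D_y\chi\cdot D_yv\big)} .
\]
By the Cauchy--Schwarz inequality and \eqref{eq:gap}, the right side is at most
$C(\int\chi^2a[v])^{1/2}(\int_{U_t}e[u])^{1/2}$. Hence
$\int\chi^2a[v]\le C\int_{U_t}e[u]$, which implies \eqref{eq:torus}.

\emph{The inductive step.} Let $q\ge2$. By \eqref{eq:additive}, (A3) and the case
$q=1$, it suffices to treat average-free $u$. If \eqref{eq:torus} fails, there
are average-free $u_\nu\in\T(q,k,t)$ with
\begin{equation}\label{eq:fail}
\int_{U_s}a[u_\nu]^+>\nu\int_{U_t}e[u_\nu].
\end{equation}
The left side is finite and positive, so after multiplying $u_\nu$ by a constant
we may assume that
\[
\int_{U_s}\av{|u_\nu|^2}+\int_{U_t}e[u_\nu]=1 .
\]
For $b\in\A_q(\R^m)$, the real function $f_{\nu,b}=\G(r^{-\alpha}u_\nu,b)$
satisfies
\begin{equation}\label{eq:f}
\av{|D_{(r,y)}f_{\nu,b}|^2}\le C\,e[u_\nu]\qquad\text{a.e.\ on }U_t .
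\end{equation}
Take $b=q\pt0$ and apply, for a.e.\ $\theta$, the Poincar\'e inequality
$\int_{U_t}f^2\le C\int_{U_s}f^2+C\int_{U_t}|Df|^2$. We find that
$\int_{U_t}\av{|u_\nu|^2}\le C$. By the Caccioppoli inequality the left side of
\eqref{eq:fail} is bounded. Therefore $\int_{U_t}e[u_\nu]\to0$, and
$\int_{U_s}\av{|u_\nu|^2}\to1$.

By (A2), a subsequence converges locally uniformly to a non-zero average-free
$\varphi\in\T(q,k,t)$. By \eqref{eq:f}, $\G(r^{-\alpha}\varphi,b)$ depends only
on $\theta$ for every $b$, and hence so does $r^{-\alpha}\varphi$. Thus $\varphi$
is as in Lemma~\ref{lem:cyl} with $J\ge2$, and in particular every $q_j<q$.

Put $k'=q!\,k$ and $t'=(s+t)/2$. Each $\gamma_j$ is $2\pi k'$-periodic, so there
is $\eta>0$ with $|\gamma_j-\gamma_l|\ge3\eta$ on $\R$ for $j\ne l$. For large
$\nu$ we have $\G(u_\nu,\varphi)<\eta r^\alpha$ on $U_{t'}\times\R$. At each point
of this set exactly $q_j$ values of $u_\nu$, counted with multiplicity, lie
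within $\eta r^\alpha$ of $r^\alpha\gamma_j(\theta)$. They define a continuous
$2\pi k'$-periodic function $u_\nu^{(j)}$. These functions have disjoint graphs
and their superposition is $u_\nu$, so $u_\nu^{(j)}\in\T(q_j,k',t')$. The
induction hypothesis gives
\[
\int_{U_s}a[u_\nu]^+\le\sum_{j=1}^J\int_{U_s}a[u_\nu^{(j)}]^+
\le C\sum_{j=1}^J\int_{U_{t'}}e[u_\nu^{(j)}]=C\int_{U_{t'}}e[u_\nu],
\]
with $C$ independent of $\nu$. This contradicts \eqref{eq:fail} for large $\nu$.
\end{proof}

\section{A priori estimates: Part II}\label{sec:II}

\begin{proof}[Proof of Theorem~\ref{thm:key}]
We may assume that $Z=0$, $\rho=1$ and $L=\{x=0\}$. Put $h=h_0$ and
\[
g=rD_ru-\alpha u=h-y\cdot D_yu .
\]
The choice $\xi=\frac12(1-|X|^2)^+(x,0)$ in \eqref{eq:inner} gives
\[
\int_{B_1}(1-|X|^2)|D_yu|^2=\int_{B_1}\big(r^2|Du|^2-2(X\cdot Du)\cdot(rD_ru)\big).
\]
Substitute $r^2|Du|^2=|rD_ru|^2+|D_\theta u|^2+r^2|D_yu|^2$, and then
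$rD_ru=\alpha u+g$ and $X\cdot Du=\alpha u+h$. The terms in $u\cdot g$ cancel, and
we are left with
\begin{equation}\label{eq:identity}
\begin{split}
2\alpha W(0,1)={}&\int_{B_1}\big(|D_\theta u|^2-\alpha^2|u|^2\big)\\
&+\int_{B_1}\big(|g|^2-2g\cdot h+(r^2+|X|^2-1)|D_yu|^2\big).
\end{split}
\end{equation}
The second integral is at most $C\int_{B_1}(|h|^2+|D_yu|^2)$.

To bound the first, let $B^+_R=\{(r,y):r>0,\ r^2+|y|^2<R^2\}$. The expressions
$a[u]$ and $e[u]$ commute with dilations of the domain and with translations in
$y$. So Lemma~\ref{lem:torus}, with $k=1$, $s=1/4$ and $t=1/2$, gives for every
$p=(r_p,y_p)\in B_1^+$
\[
\int_{\{|(r,y)-p|<r_p/4\}}a[u]^+\le C\int_{\{|(r,y)-p|<r_p/2\}}e[u],
\qquad C=C(n,m,q,\alpha).
\]
Both domains of integration lie in $B_2^+$, and on them $r_p/2<r<3r_p/2$.
Multiply by $r_p^{2-n}$ and integrate over $p\in B_1^+$. A given
$(r,y)\in B_1^+$ lies in the domain on the left whenever $|p-(r,y)|<r/5$, hence
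for a set of $p\in B_1^+$ of measure at least $c(n)r^{n-1}$. A given
$(r,y)\in B_2^+$ lies in the domain on the right only if $|p-(r,y)|<r$. By
Fubini's theorem, $\int_{B_1^+}r\,a[u]^+\le C\int_{B_2^+}r\,e[u]$. Therefore
\begin{align*}
\int_{B_1}\big(|D_\theta u|^2-\alpha^2|u|^2\big)=2\pi\int_{B_1^+}r\,a[u]
&\le C\int_{B_2}\big(|g|^2+r^2|D_yu|^2\big)\\
&\le C\int_{B_2}\big(|h|^2+|D_yu|^2\big).
\end{align*}
Together with \eqref{eq:identity}, this proves the theorem.
\end{proof}

\section{Decay lemmas for the Weiss energy}\label{sec:decay}

\begin{definition}
Let $M\ge8$ be an integer. For $n\ge3$, a set $A\subset\R^n$ is \emph{$M$-thin at
scale $\rho$} if every subset of $A$ of diameter at most $\rho$ lies within
distance $\rho/M$ of some affine $(n-3)$-plane. For $n=2$, only the empty set is
$M$-thin.
\end{definition}

\begin{lemma}\label{lem:slow}
There is $\delta=\delta(n,m,q,\alpha,M)\in(0,1]$ such that, for every minimizer
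$u$ on $B_3$ and every $\rho\in(0,1/8]$, the set
\[
A(\rho)=\{Z\in B_1:\ W(Z,8\rho)<(1+\delta)W(Z,\rho)\}
\]
is $M$-thin at scale $\rho$.
\end{lemma}

\begin{proof}
If it is not, we can successively choose $Z_0,\dots,Z_{n-2}\in A(\rho)$, at
mutual distances at most $\rho$, so that each $Z_j$ with $j\ge1$ is at distance
greater than $\rho/M$ from the affine span of its predecessors. Let $L$ be the
$(n-2)$-dimensional span of the vectors $(Z_j-Z_0)/\rho$. Every unit vector in
$L$ is a combination of these vectors with coefficients bounded by $C(n,M)$.
Since $(Z_j-Z_0)\cdot Du=h_{Z_0}-h_{Z_j}$, we get
\[
\rho^2|D_Lu|^2\le C\sum_j|h_{Z_j}|^2 .
\]
As $B_{2\rho}(Z_l)\subset B_{4\rho}(Z_j)$ for all $j,l$, Theorem~\ref{thm:key}
gives $W(Z_l,\rho)\le C\sum_jP(Z_j,4\rho)$ for each $l$.

For $4\rho\le\sigma\le8\rho$ we have $P(Z,4\rho)\le2^{n+2\alpha}P(Z,\sigma)$. So
Lemma~\ref{lem:mono} gives $P(Z,4\rho)\le C(W(Z,8\rho)-W(Z,\rho))$. Summing over
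$l$, and then using $Z_j\in A(\rho)$, we obtain
\[
\sum_jW(Z_j,\rho)\le C_*\sum_j\big(W(Z_j,8\rho)-W(Z_j,\rho)\big)
<C_*\delta\sum_jW(Z_j,\rho),
\]
where $C_*=C_*(n,m,q,\alpha,M)\ge1$. This is impossible for $\delta=1/C_*$.
\end{proof}

\begin{lemma}\label{lem:cover}
Let $d\in(n-3,n-2]$. There are an integer $M\ge8$ and numbers $\kappa\in(0,1)$
and $C_1$, depending only on $n$ and $d$, with the following property. For each
$j\ge1$ let $A_j$ be $M$-thin at scale $M^{-j}$, and put
\[
E_\ell=\big\{Z\in B_1:\ \#\{j\in\{1,\dots,\ell\}:Z\notin A_j\}<\kappa\ell\big\}.
\]
If $n=2$, then $E_\ell$ is empty. If $n\ge3$, then $E_\ell$ is covered by
finitely many cubes $F$ with $\sum(\diam F)^d\le C_12^{-\ell}$.
\end{lemma}

\begin{proof}
For $n=2$ the $A_j$ are empty and any $M,\kappa$ will do. Let $n\ge3$. Use nested
grids of half-open cubes in which a cube of generation $j$ has diameter $M^{-j}$
and has $M^n$ children. By thinness, at most $C_0M^{n-3}$ children of a cube of
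generation $j$ meet $A_j$, where $C_0=C_0(n)\ge1$. Put $\kappa=(d-n+3)/6$ and
choose $M\ge8$ with $M^{3\kappa}\ge4C_0$. Let $C_1$ be the number of cubes of
generation $1$ that meet $B_1$.

Fix $\mathcal I\subset\{1,\dots,\ell\}$ with $\#\mathcal I<\kappa\ell$. Consider
the points of $B_1$ that lie in $A_j$ for every
$j\in\{1,\dots,\ell\}\setminus\mathcal I$. Counting children generation by
generation, we cover them by at most
\[
C_1(C_0M^{n-3})^{\ell-\#\mathcal I}M^{n\,\#\mathcal I}
\le C_1C_0^\ell M^{(n-3+3\kappa)\ell}
\]
cubes of generation $\ell+1$. There are at most $2^\ell$ choices of $\mathcal I$.
So $E_\ell$ is covered by cubes with
\[
\sum(\diam F)^d\le C_1(2C_0)^\ell M^{(n-3+3\kappa-d)\ell}
=C_1(2C_0M^{-3\kappa})^\ell\le C_12^{-\ell}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Take $M,\kappa,C_1$ from Lemma~\ref{lem:cover} and $\delta$ from
Lemma~\ref{lem:slow}, and let $A_j=A(M^{-j})$. Choose $\ell_0\ge1$ with
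$C_12^{1-\ell_0}\le\tau$. Let $T$ be the part of $B_1\cap\{\N_u\ge\alpha\}$ lying
in $\bigcup_{\ell\ge\ell_0}E_\ell$, and let $G$ be the rest. Then (i) holds.

Let $Z\in G$. The function $W(Z,\cdot)$ is non-negative and non-decreasing. Since
$M\ge8$,
\[
W(Z,M^{-j})\le(1+\delta)^{-1}W(Z,M^{-j+1})\qquad\text{whenever }Z\notin A_j .
\]
For $\ell\ge\ell_0$ this applies to at least $\kappa\ell$ indices $j\le\ell$, so
$W(Z,M^{-\ell})\le(1+\delta)^{-\kappa\ell}W(Z,1)$. Define $\mu\in(0,1)$ by
$M^{2\mu}=(1+\delta)^\kappa$; it does not depend on $\tau$. By monotonicity,
\[
W(Z,\rho)\le M^{2\mu\ell_0}\rho^{2\mu}\,W(Z,1)\qquad\text{for }0<\rho\le1 .
\]
By \eqref{eq:length}, the $L^2(B_1)$ distance between $u_{Z,\rho}$ and
$u_{Z,\sigma}$ is at most $C\rho^\mu W(Z,1)^{1/2}$ when
$\rho/2\le\sigma\le\rho\le1$. Summing a geometric series gives the same bound for
all $\sigma\le\rho$. So $u_{Z,\rho}$ converges in $L^2(B_1)$ as
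$\rho\downarrow0$, and the limit $\psi^{(Z)}$ satisfies \eqref{eq:decay}. Since
$u_{Z,\rho}(\lambda X)=\lambda^\alpha u_{Z,\lambda\rho}(X)$, the limit is
homogeneous of degree $\alpha$ and the convergence holds in
$L^2_{\rm loc}(\R^n)$. By (A2) the limit is a minimizer.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
The assertion about frequencies follows from Corollary~\ref{cor:cyl}. If $n=2$,
every tangent function is cylindrical. If in this case zeros $Z_\nu\ne Z$
converged to $Z\in\Omega$, the scales $|Z_\nu-Z|$ would produce a tangent function
with a zero on the unit circle, contrary to Corollary~\ref{cor:cyl}.

For $n\ge3$ the dimension bound is Almgren's stratification argument, which we
recall. Fix $d\in(n-3,n-2]$ and take $M$ from Lemma~\ref{lem:cover}. Suppose that
$Z\in\Sigma_{u,q}$ has no cylindrical tangent function. Then for some integer
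$\nu$ and all $\rho\le1/\nu$, the set
\[
\{Y\in\overline{B_\rho(Z)}\cap\Omega:\ \N_u(Y)\ge\N_u(Z)-1/\nu\}
\]
lies within $\rho/M$ of an affine $(n-3)$-plane. Indeed, otherwise choose an
offending $\rho_\nu\le1/\nu$ for each $\nu$, and a tangent function $\varphi$
along a subsequence of these scales. By \eqref{eq:usc} the rescaled sets
accumulate only on $S(\varphi)$, whose dimension is at most $n-3$. This
contradicts the choice of $\rho_\nu$.

The set of such $Z$ is thus a countable union of sets $A$ on each of which one
$\nu$ works, and both $\diam A$ and the oscillation of $\N_u$ are less than
$1/\nu$. After a translation and a dilation by $\nu$, such a set lies in $B_1$
and is $M$-thin at every scale $\rho\le1$. Apply Lemma~\ref{lem:cover} with
$A_j=A$ for all $j$. Then $A\subset E_\ell$ for every $\ell$, so $\Ha^d(A)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
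Fix $\alpha\in\Lambda$ and $d\in(n-3,n-2]$, and let $\mu=\mu(n,m,q,\alpha,d)$.
Cover $\Omega$ by countably many balls whose triples lie in $\Omega$. Apply
Lemma~\ref{lem:main} in each of them, after rescaling, and let $\tau\downarrow0$.
We find that at all $Z$ with $\N_u(Z)=\alpha$, apart from an $\Ha^d$-null set
(empty if $n=2$), the estimate \eqref{eq:expansion} holds with $\mu_Z=\mu$ for
some minimizer $\psi^{(Z)}$ homogeneous of degree $\alpha$. This function is the
limit of $u_{Z,\rho}$, so it is unique and average-free.

If $\psi^{(Z)}$ were zero, we would have $H(Z,\rho)\le C_Z\rho^{2\mu}$ for small
$\rho$. But $\rho\,\partial_\rho\log H=2(N_u-\alpha)\to0$, so
$H(Z,\rho)\ge c\rho^{\mu}$ for some $c>0$ and all small $\rho$. Hence
$\psi^{(Z)}$ is non-zero, and $\psi^{(Z)}/\|\psi^{(Z)}\|_{L^2(B_1)}$ is the only
tangent function at $Z$.

By (a), every $Z\in\Sigma_{u,q}$ outside a set of dimension at most $n-3$ has a
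cylindrical tangent function and a frequency in the countable set $\Lambda$. So
the set where the first assertion of (b) fails is $\Ha^d$-null for every
$d\in(n-3,n-2]$, and is empty if $n=2$. The choice $d=n-2$ gives the last
assertion.
\end{proof}

\begin{proof}[Proof of Theorem~A and the Corollary]
We may assume that $\Omega$ is connected and that $u_f$ is non-zero, since
otherwise $\Sigma_u$ is empty. Then $\Sigma_{u,q}=\Sigma_{u_f,q}$ is the set of
zeros of $u_f$. Apply Theorem~\ref{thm:main}(a),(b) to $u_f$. By
Corollary~\ref{cor:cyl}, $\psi^{(Z)}=\varphi^{(Z)}\circ Q_Z$ with $\varphi^{(Z)}$
as in \eqref{eq:form}. At each $X$, pair the values of $u_f(Z+X)$ with those of
$\psi^{(Z)}(X)$ so as to realize the distance $\G$, and let
$\epsilon_j^{(Z)}(X)$ be the differences. They sum to zero because both functions
are average-free, and \eqref{eq:expansion} is the required estimate.

For the Corollary, let $Y\in S_k$, with $S_k$ as in Theorem~B. By continuity
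there is an open ball $B^Y$ centred at $Y$ on which
\begin{equation}\label{eq:clusters}
u=u^{(1)}+\dots+u^{(k)},
\end{equation}
where the $u^{(j)}$ are minimizers with disjoint graphs. At every
$Z\in S_k\cap B^Y$ each $u^{(j)}$ has just one distinct value, so $Z$ is a zero
of each $u^{(j)}_f$. If $u_f^{(j)}$ vanishes identically, then $u^{(j)}$ consists
of copies of one harmonic function. This is not so for all $j$, because
$Y\in\Br_u$. Theorem~A applies to the remaining summands. Since countably many of
the balls $B^Y$ cover $S_k$, the Corollary follows.
\end{proof}

The rest of the article is needed only for Theorem~B.

\begin{lemma}\label{lem:graph}
Let $n\ge3$ and $\alpha>0$. There is
$\varepsilon=\varepsilon(n,m,q,\alpha)\in(0,1/2)$ with the following property.
Let $u$ be a non-zero average-free minimizer on $B_{2/\varepsilon}$ with
$\N_u(0)\ge\alpha$ and $N_u(0,1/\varepsilon)\le\alpha+\varepsilon$. Let $G$ be
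given by Lemma~\ref{lem:main} with $d=n-2$ and $\tau=5^{2-n}/2$. Then
$G\cap B_{1/4}$ is the graph of a $1$-Lipschitz function over a subset of an
$(n-2)$-dimensional subspace.
\end{lemma}

\begin{proof}
Suppose that $u_\nu$, $G_\nu$ are counterexamples for $\varepsilon=1/\nu$,
normalized so that $\|u_\nu\|_{L^2(B_1)}=1$. By Lemma~\ref{lem:tangent} we may
assume that $u_\nu\to\varphi$. Fix an $(n-2)$-dimensional subspace
$L\supset S(\varphi)$. There are distinct $Y_\nu,Z_\nu\in G_\nu\cap B_{1/4}$ such
that $\omega_\nu=(Y_\nu-Z_\nu)/|Y_\nu-Z_\nu|$ satisfies
$\dist(\omega_\nu,L)\ge1/\sqrt2$. Pass to a subsequence with $Z_\nu\to Z$ and
$\omega_\nu\to\omega$.

By \eqref{eq:usc}, $Z\in S(\varphi)$. Hence $(u_\nu)_{Z_\nu,1}\to\varphi$ in
$L^2(B_1)$, and $W_{u_\nu}(Z_\nu,1)\to W_\varphi(Z,1)=0$. Put
$\rho_\nu=2|Y_\nu-Z_\nu|\le1$ and $w_\nu=(u_\nu)_{Z_\nu,\rho_\nu}$. Using
\eqref{eq:decay} at the radii $1$ and $\rho_\nu$, we see that $w_\nu\to\varphi$
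in $L^2(B_1)$, and so locally uniformly in $B_1$. Since
$\N_{w_\nu}(\omega_\nu/2)=\N_{u_\nu}(Y_\nu)\ge\alpha$, \eqref{eq:usc} gives
$\omega/2\in S(\varphi)\subset L$. This contradicts
$\dist(\omega,L)\ge1/\sqrt2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(c)]
For $n=2$ this follows from (a). Let $n\ge3$ and $\N_u(Z_0)=\alpha$, and take
$\varepsilon$ from Lemma~\ref{lem:graph}. Choose $\sigma_0$ with
$B_{3\sigma_0}(Z_0)\subset\Omega$ and $N_u(Z_0,\sigma_0)<\alpha+\varepsilon$. By
continuity there is $\sigma\in(0,\varepsilon\sigma_0/10)$ such that
$N_u(Z,\sigma_0)<\alpha+\varepsilon$ for all $Z\in B_\sigma(Z_0)$. It suffices to
show that $K=B_\sigma(Z_0)\cap\{\N_u\ge\alpha\}$ is countably
$(n-2)$-rectifiable and has finite measure, for then $V_\alpha$ can be taken to
be the union of these balls.

Let $F\subset K$ have diameter $\rho>0$, and pick $Z\in F$. Since
$5\rho/\varepsilon\le\sigma_0$, Lemmas~\ref{lem:main} and~\ref{lem:graph} apply
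to $u_{Z,5\rho}$, and the rescaled copy of $F$ lies in $B_{1/4}$. Hence $F$ is
the union of a Lipschitz graph of $\Ha^{n-2}$ measure at most $C(n)\rho^{n-2}$
and of countably many sets $F_j\subset F$ with
\[
\sum_j(\diam F_j)^{n-2}\le\tfrac12(\diam F)^{n-2}.
\]
The same is trivially true if $F$ is a point. Start with $F=K$, repeat with each
$F_j$, and so on. This produces countably many Lipschitz graphs of total measure
at most $2C(n)(\diam K)^{n-2}$. For every $\ell$, the rest of $K$ is covered by
sets $F$ with $\sum(\diam F)^{n-2}\le2^{-\ell}(\diam K)^{n-2}$, so it is
$\Ha^{n-2}$-null.
\end{proof}

\begin{proof}[Proof of Theorem~B]
(i) Near a point with $q$ distinct values, $u$ splits into single-valued
minimizers, so $S_q$ is empty. The set $\Br_u$ is closed in $\Omega$, and the
number of distinct values of $u$ is lower semicontinuous.

(ii) Call a set \emph{admissible} if it is locally compact, is countably
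$(n-2)$-rectifiable, and has finite $\Ha^{n-2}$ measure near each of its points.
The locally compact subsets of $\R^n$ are the sets $O\cap F$ with $O$ open and
$F$ closed. Intersection with such a set preserves admissibility, and the
complement of $O\cap F$ is the disjoint union of $\R^n\setminus O$ and
$O\setminus F$. So a finite union of admissible sets is also a finite disjoint
union of admissible sets. As $S_k\cap B$ is compact by (i), it suffices to cover
a relative neighbourhood of each $Y\in S_k\cap B$ by finitely many admissible
sets.

By \eqref{eq:clusters} and the sentences following it,
$S_k\cap B^Y$ lies in the zero set $\Sigma$ of a non-zero average-free minimizer
$v=u_f^{(j)}$ on $B^Y$. List $\Lambda\cup\{0\}$ as $0=\alpha_0<\alpha_1<\cdots$.
Let $V_0=\emptyset$, and for $l\ge1$ let $V_{\alpha_l}$ be given by
Theorem~\ref{thm:main}(c) for $v$. The sets
\[
\Gamma_l=\Sigma\cap\{\alpha_l\le\N_v<\alpha_{l+1}\}
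\]
are locally compact by upper semicontinuity, and finitely many of them cover
$\Sigma$ near $Y$. Each $\Gamma_l\cap V_{\alpha_l}$ is admissible. On
$\Gamma_l\setminus V_{\alpha_l}$ the frequency is not in $\Lambda$, so this set
is $\Ha^{n-2}$-null by Theorem~\ref{thm:main}(a), and is admissible too. This
proves the decomposition. Countably many balls $B$ as in (ii) cover $S_k$, so
$\Br_u$ is countably $(n-2)$-rectifiable.

(iii) This part is independent of the estimates above, and the argument is that
of \cite{KW}. Suppose that $\Ha^{n-2}(\Br_u\cap B)=0$. The complement in an open
ball of a relatively closed $\Ha^{n-2}$-null set is connected and simply
connected \cite[Appendix]{SW}. The local harmonic branches of $u$ continue
analytically along all paths in $B\setminus\Br_u$. So there
$u=\sum_j\pt{u_j}$ with single-valued harmonic $u_j$. These functions are locally
bounded in $B$, and closed $\Ha^{n-2}$-null sets are removable for bounded
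harmonic functions. Thus the $u_j$ extend harmonically to $B$, and by continuity
$u=\sum_j\pt{u_j}$ on $B$. Hence $\Br_u\cap B$ is empty.
\end{proof}

\begin{thebibliography}{DMSV18}

\bibitem[Alm00]{Alm} F.~J. Almgren, Jr., \emph{Almgren's big regularity paper},
World Scientific Monograph Series in Mathematics, vol.~1, World Scientific, 2000.

\bibitem[CN13]{CN} J.~Cheeger and A.~Naber, \emph{Quantitative stratification and
the regularity of harmonic maps and minimal currents}, Comm. Pure Appl. Math.
\textbf{66} (2013), 965--990.

\bibitem[CSV19]{CSV} M.~Colombo, L.~Spolaor and B.~Velichkov, \emph{Almost
everywhere uniqueness of blow-up limits for the lower dimensional obstacle
problem}, arXiv:1908.01413.

\bibitem[DMSV18]{DMSV} C.~De~Lellis, A.~Marchese, E.~Spadaro and D.~Valtorta,
\emph{Rectifiability and upper Minkowski bounds for singularities of harmonic
$Q$-valued maps}, Comment. Math. Helv. \textbf{93} (2018), 737--779.

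\bibitem[DS11]{DS} C.~De~Lellis and E.~Spadaro, \emph{$Q$-valued functions
revisited}, Mem. Amer. Math. Soc. \textbf{211} (2011), no.~991.

\bibitem[FRS24]{FRS} A.~Figalli, X.~Ros-Oton and J.~Serra, \emph{The singular set
in the Stefan problem}, J. Amer. Math. Soc. \textbf{37} (2024), 305--389.

\bibitem[FS21]{FS} F.~Franceschini and J.~Serra, \emph{Free boundary partial
regularity in the thin obstacle problem}, arXiv:2112.11104.

\bibitem[KW13]{KW13} B.~Krummel and N.~Wickramasekera, \emph{Fine properties of
branch point singularities: two-valued harmonic functions}, arXiv:1311.0923.

\bibitem[KW17]{KW} B.~Krummel and N.~Wickramasekera, \emph{Fine properties of
branch point singularities: Dirichlet energy minimizing multi-valued functions},
arXiv:1711.06222.

\bibitem[KW26a]{KW3} B.~Krummel and N.~Wickramasekera, \emph{Analysis of
singularities of area-minimizing currents, Part~III}, arXiv:2607.13356.

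\bibitem[KW26b]{KW4} B.~Krummel and N.~Wickramasekera, \emph{Analysis of
singularities of area-minimizing currents, Part~IV}, arXiv:2611.40208.

\bibitem[Kuk00]{Kuk} I.~Kukavica, \emph{Quantitative, uniqueness, and vortex
degree estimates for solutions of the Ginzburg--Landau equation}, Electron. J.
Differential Equations (2000), no.~61.

\bibitem[Sim93]{Sim93} L.~Simon, \emph{Cylindrical tangent cones and the singular
set of minimal submanifolds}, J. Differential Geom. \textbf{38} (1993), 585--652.

\bibitem[Sim95]{Sim95} L.~Simon, \emph{Rectifiability of the singular set of
energy minimizing maps}, Calc. Var. Partial Differential Equations \textbf{3}
(1995), 1--65.

\bibitem[SW16]{SW} L.~Simon and N.~Wickramasekera, \emph{A frequency function and
singular set bounds for branched minimal immersions}, Comm. Pure Appl. Math.
\textbf{69} (2016), 1213--1258.

\bibitem[Wei99]{Wei} G.~S. Weiss, \emph{A homogeneity improvement approach to the
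obstacle problem}, Invent. Math. \textbf{138} (1999), 23--50.

\bibitem[Wic14]{Wic} N.~Wickramasekera, \emph{A general regularity theory for
stable codimension 1 integral varifolds}, Ann. of Math. (2) \textbf{179} (2014),
843--1007.

\end{thebibliography}

\end{document}
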